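\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\z}{\mathfrak z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title[Negative $K$-theory of regular coherent rings]
{Regular coherent rings with nonzero\\ negative $K$-theory}
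\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over every field we construct a commutative local factorial domain $S$, coherent and of weak global dimension two, such that $K_{-n}(S)\neq0$ for all $n\ge2$. In characteristic zero we also have $K_0(S[t_1,t_2])\ne K_0(S)$. This answers a question of Swan, shows that the known range of homotopy invariance for regular coherent rings is optimal, and disproves Vogel's conjecture on Nil groups.
\end{abstract}

\maketitle

\section{Introduction}

Rings are commutative. A ring is \emph{regular coherent} if every finitely presented module has a finite resolution by finitely generated projective modules. For a regular \emph{Noetherian} ring $R$, the fundamental theorems of Grothendieck, Bass and Quillen give
\begin{equation}\label{eq:classical}
K_{-n}(R)=0\quad(n\ge1),\qquad K_m(R)=K_m(R[t_1,\dots,t_d])\quad(\text{all }m,d).
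\end{equation}
We settle the problem of whether \eqref{eq:classical} holds for regular coherent rings. The classical proofs break down because $R[t]$ need not be coherent, as Soublin showed \cite[Example 7.3.13]{Gl}.

\subsection*{Previous results}
Let $R$ be regular coherent.
\begin{itemize}
\item If all polynomial rings over $R$ are coherent, then \eqref{eq:classical} holds. This is due to Bass and Gersten; see \cite{Ge} and \cite[Theorem 3.33]{AGH}. It applies when $R$ has weak global dimension at most $1$ or global dimension at most $2$ \cite[\S7.3]{Gl}.
\item One always has $K_{-1}(R)=0$. Indeed, Schlichting \cite{Sc} proved that $K_{-1}$ vanishes for every small abelian category. He conjectured the same for all negative $K$-groups, and the first half of \eqref{eq:classical} is this conjecture for finitely presented $R$-modules.
\item Homotopy invariance holds in one variable, in nonnegative degrees (Waldhausen \cite{Wa}, Swan \cite{Sw}). Swan left open whether $K_0(R)=K_0(R[t_1,\dots,t_d])$ for $d\ge2$; see also the introduction of \cite{Pa}. The best general result is
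\begin{equation}\label{eq:range}
K_m(R)=K_m(R[t_1,\dots,t_d])\qquad\text{for } d\le m+1 .
\end{equation}
See Burklund and Levy \cite[\S1]{BL}, who prove it for stable categories with a bounded $t$-structure and note that for rings it also follows from work of Waldhausen and Davis.
\end{itemize}
Vogel conjectured that Waldhausen's reduced Nil groups vanish for a larger class of ``regular'' rings, which contains all rings of finite global dimension \cite[\S\S2 and 4]{Bi}.

On the negative side, Neeman \cite{Ne} disproved Schlichting's conjecture with an abelian category built from acyclic complexes of vector bundles on a singular curve. Efimov \cite{Ef} showed that the theorem of the heart fails for $K_{-3}$. Kelly \cite{Ke} constructed non-Noetherian rings of Krull dimension one with $K_{-d}\ne0$, and Parra \cite{Pa} records a non-coherent ``$2$-coherent regular'' ring with $K_{-1}\neq0$. To our knowledge, no regular coherent ring violating either half of \eqref{eq:classical} was known.

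\subsection*{New results}

\begin{thm}\label{thm:main}
Let $k$ be a field. There is a local $k$-algebra $S$, countable if $k$ is countable, with the following properties.
\begin{enumerate}
\item[(a)] $S$ is a unique factorization domain, and the kernel of every matrix over $S$ is free of finite rank. In particular, $S$ is regular coherent of weak global dimension at most $2$.
\item[(b)] For every $n\ge2$, the group $K_{-n}(S)$ has an element of infinite order.
\item[(c)] If $\operatorname{char}k=0$, then $NK_{-1}(S)\ne0$. Moreover, for $m\ge-1$ the map $K_m(S)\to K_m(S[t_1,\dots,t_d])$ is an isomorphism if and only if $d\le m+1$.
\end{enumerate}
\end{thm}

Thus $K_{-1}$ is the only negative $K$-group that regular coherence forces to vanish, and the range \eqref{eq:range} is optimal for every $m$. The homological dimensions of $S$ are also as small as possible. By the first item above, its weak global dimension is exactly $2$ and its global dimension is at least $3$. For countable $k$ the global dimension is exactly $3$, because the two dimensions differ by at most one for a countable ring \cite{Je}.

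\begin{cor}\label{cor:main}
Let $S$ be the ring of Theorem \ref{thm:main} for $k=\Q$.
\begin{enumerate}
\item Some finitely generated projective $S[t_1,t_2]$-module is not stably free. So Swan's question has a negative answer.
\item The factorial domain $C=S[t_1,t_2]$ has global dimension $5$, and its reduced Nil group $\widetilde{\mathrm{Nil}}_0(C)\cong NK_1(C)$ is nonzero. So Vogel's conjecture is false.
\end{enumerate}
\end{cor}

\begin{proof}
By (c), $K_0(S[t_1,t_2])\ne K_0(S)=\Z$, and $K_1(C)=K_1(S)\neq K_1(C[t_3])$. The global dimension of $C$ is given by Hilbert's syzygy theorem. For the identification of the Nil group, see \cite[III.3]{We}.
\end{proof}

The introduction of \cite{Pa} announces that commutative $n$-coherent regular rings are $K_0$-regular. If $K_0$-regularity has its usual meaning, allowing any number of variables, Corollary \ref{cor:main} shows that this cannot hold for $n=1$. We do not decide whether (c) has an analogue in positive characteristic.

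\subsection*{Method}
The construction adapts an idea of Barucci, Gabelli and Roitman \cite[\S2.3]{BGR}. They start with a domain that has a defect and repeatedly pass from $D$ to the generic extension $D[Z,d/Z]$. The generic elements force a good property on the union. The defect survives, because $D$ can be recovered from the extension: it is the part of degree zero, that is, the ring of $\GL_1$-invariants.

We replace $\GL_1$ by $\GL_r$, and the generic factor of an element by a generic basis of a module of syzygies (\S\ref{sec:embed}). This step is also related to Cox rings and to the generic free resolutions of Hochster and Bruns \cite{Br}. Our defect is a class in negative $K$-theory.

The difficulty is that the retraction $Z\mapsto1$ of \cite{BGR} has no analogue here; classes in $K_{-1}$, for example, must die. Our substitute is Proposition \ref{prop:extend}: a continuous family of valuations on a ring of invariants extends to the whole ring. It is in the spirit of the Kempf--Ness theorem and of the invariant valuations of Luna and Vust. A sphere of valuations then detects a negative $K$-class (\S\ref{sec:detect}). For earlier links between negative $K$-theory and dual complexes or analytic spaces, see \cite{We2,Da}.

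\section{Preliminaries on invariants}

Fix a prime field $\F$. Algebras are $\F$-algebras, and \emph{affine} means finitely generated over $\F$. For subspaces $V,W$ of an algebra, $VW$ is the $\F$-span of the products, and $V^0=\F$.

Let $G$ be the group scheme $\GL_r$ over $\F$. A $G$-module is an $\F[G]$-comodule. An element $f$ of a $G$-module generates a finite-dimensional submodule $\gen f$. It is the smallest subspace $V$ such that the coaction sends $f$ into $V\otimes\F[G]$. A \emph{$G$-domain} is a $G$-algebra that is a domain. We use the following theorems of Hilbert, Nagata and Haboush \cite[Chapter 1 and its appendix]{MFK}.
\begin{enumerate}
\item[(G1)] If $A$ is an affine $G$-algebra, then $A^G$ is affine.
\item[(G2)] If $A\to A'$ is a surjection of affine $G$-algebras, then every element of $A'^G$ has a positive power in the image of $A^G$.
\item[(G3)] If $\F=\Q$, then $IA\cap A^G=I$ for every $G$-algebra $A$ and every ideal $I$ of $A^G$.
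\end{enumerate}

\begin{lem}\label{lem:inv}
Let $A$ be a $G$-algebra.
\begin{enumerate}
\item If $V,W\subseteq A$ are $G$-submodules and $f\in(V+W)^G$, then $f^N\in\sum_{i+j=N}(V^iW^j)^G$ for some $N\ge1$.
\item If $f,g\in A$, then $\gen f^{N+1}\gen g=\gen f^N\gen{fg}$ for some $N\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that $V$ and $W$ are finite-dimensional. Let $s,t,u$ be invariant indeterminates. Apply (G2) to the element $fu$ and the surjection $\F[Vs,Wt]\to\F[(V+W)u]$ given by $s,t\mapsto u$. Then take bihomogeneous components.

(2) After multiplication by a power of the determinant, the coaction of $f$ is a polynomial over $A$ whose coefficients span $\gen f$. The same holds for $g$, and the coefficients of the product of these two polynomials span $\gen{fg}$. The assertion is therefore the Dedekind--Mertens lemma, which holds even for the additive groups generated by the coefficients \cite{No}.
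\end{proof}

For a $G$-domain $A$ and a prime $\p$ of $A^G$, put
\[
N_A(\p)=\{f\in A:(\gen fA)^G\subseteq\p\}.
\]

\begin{lem}\label{lem:N}
$N_A(\p)$ is the largest $G$-stable ideal $I$ with $I^G\subseteq\p$. It is prime, and it contracts to $\p$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:inv}(1), the $G$-stable ideals $I$ with $I^G\subseteq\p$ are closed under finite sums. Their union is thus the largest one, and it clearly equals $N_A(\p)$. It contains $\p$, because $(aA)^G=aA^G$ for $a\in A^G$, as $A$ is a domain.

Let $f,g\notin N_A(\p)$. Choose invariants $a\in\gen fA$ and $b\in\gen gA$ outside $\p$. By Lemma \ref{lem:inv}(2), $a^{N+1}b\in\gen{fg}A$ for some $N$. Hence $fg\notin N_A(\p)$.
\end{proof}

\section{Extending families of valuations}

Let $\Delta$ be a nonempty compact space. Let $\Gamma$ consist of the continuous functions $\Delta\to\R$ together with the constant function $\infty$. Sums, minima and inequalities in $\Gamma$ are pointwise.

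\begin{dfn}
Let $\p$ be a prime of an algebra $A$. A \emph{$\Delta$-family on $A$ centred at $\p$} is a map $v:A\to\Gamma$ such that $v(0)=\infty$,
\[
v(fg)=v(f)+v(g),\qquad v(f+g)\ge\min(v(f),v(g)),
\]
$v(f)$ is everywhere positive for $f\in\p$, and $v(f)=0$ for $f\notin\p$.
\end{dfn}

For such a family, $v^{-1}(\infty)$ is a prime ideal. Families pull back along homomorphisms, and a family centred at $\p$ extends to $A_\p$.

\begin{prop}\label{prop:extend}
Let $A$ be an affine $G$-domain. Every $\Delta$-family $v$ on $A^G$ centred at $\p$ extends to a $\Delta$-family on $A$ centred at $N_A(\p)$.
\end{prop}

\begin{proof}
Put $\n=N_A(\p)$ and $\z=N_A(v^{-1}(\infty))$. In this proof, a \emph{module} is a finite-dimensional $G$-submodule of $A$. There are only countably many modules, since $A$ is countable. We shall give each of them in turn the largest weight allowed by $v$ and by the earlier choices.

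Consider pairs $(W,c)$ consisting of a module $W$ and a weight $c\in\Gamma$. Multiply pairs by the rule $(W,c)(W',c')=(WW',c+c')$. Call a set of pairs \emph{admissible} if every finite product $(U,u)$ of its members, with repetitions allowed, satisfies
\begin{equation}\label{eq:adm}
v(f)\ge u\qquad\text{for all }f\in U^G.
\end{equation}
For modules $V_1,\dots,V_l$, the multigraded algebra
\begin{equation}\label{eq:multi}
\bigoplus_{e_1,\dots,e_l\ge0}(V_1^{e_1}\cdots V_l^{e_l})^G=\F[V_1t_1,\dots,V_lt_l]^G
\end{equation}
has finitely many homogeneous generators, by (G1). To prove that a finite set of pairs is admissible, it suffices to check \eqref{eq:adm} on these generators.

\smallskip
\emph{Step 1: the initial pairs.}
Choose a module $W_0\ni1$ that generates the algebra $A$, and a module $W_1$ that generates the ideal $\n$. For $b>0$ we have $(W_0^aW_1^b)^G\subseteq\p$. Since $\Delta$ is compact, $v$ of any element of $\p$ is bounded below by a positive constant. There are only finitely many generators to check, so $\{(W_0,0),(W_1,\varepsilon)\}$ is admissible for some constant $\varepsilon>0$.

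\smallskip
\emph{Step 2: the weights.}
Enumerate the modules not contained in $\z$. Suppose that we have a finite admissible set $\{(W_i,c_i)\}$ containing the initial pairs, with all $c_i\neq\infty$, and let $W$ be the next module. Choose homogeneous generators
\[
f_j\in\Big(W^{d_j}\prod_iW_i^{e_{ij}}\Big)^G
\]
of the corresponding algebra \eqref{eq:multi}, and put
\begin{equation}\label{eq:rho}
\rho(W)=\min_{j:\,d_j>0}\ \frac1{d_j}\Big(v(f_j)-\sum_ie_{ij}c_i\Big).
\end{equation}
Since $W\not\subseteq\z$, some $(WW_0^a)^G$ contains an element $f$ with $v(f)\neq\infty$. Hence $v(f_j)\ne\infty$ for some $j$ with $d_j>0$, and $\rho(W)$ is a continuous real function. Adjoin the pair $(W,\rho(W))$. The set remains admissible, since \eqref{eq:adm} holds for each $f_j$.

After running through the enumeration, put $\rho(W)=\infty$ for all modules $W\subseteq\z$ and adjoin these pairs too. This preserves admissibility, because $v=\infty$ on $\z^G$. Let $\cP$ be the set of all finite products of the pairs obtained. Then \eqref{eq:adm} holds for every $(U,u)\in\cP$.

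\smallskip
\emph{Step 3: properties of $\rho$.}
Fix $x\in\Delta$, and evaluate all functions at $x$ in this step. Every module $W\not\subseteq\z$ has a \emph{witness}: a pair $(U,u)\in\cP$ with $u<\infty$, together with an element $f\in(WU)^G$ such that
\[
v(f)=\rho(W)+u.
\]
Indeed, take a generator $f_j$ attaining the minimum \eqref{eq:rho} at $x$, and take $U=W^{d_j-1}\prod_iW_i^{e_{ij}}$.

(i) \emph{If $(V,c)\in\cP$ and $W\subseteq V$, then $\rho(W)\ge c$.}
We may assume $\rho(W)<\infty$. A witness for $W$ has $f\in(VU)^G$, so $\rho(W)+u=v(f)\ge c+u$.

In particular, $\rho$ reverses inclusions. Every module lies in some $W_0^a$, so $\rho\ge0$. Every module $W\subseteq\n$ lies in some $W_0^aW_1$, so it has $\rho(W)\ge\varepsilon$.

(ii) \emph{$\rho(VW)=\rho(V)+\rho(W)$.}
The inequality $\ge$ follows from (i). For the other inequality we may assume that $V$ and $W$ have witnesses $(U,u,f)$ and $(U',u',f')$. Then $ff'\in(VWUU')^G$, so
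\[
\rho(V)+\rho(W)+u+u'=v(ff')\ge\rho(VW)+u+u'.
\]

(iii) \emph{$\rho(V+W)\ge\min(\rho(V),\rho(W))$.}
We may assume that $V+W$ has a witness $(U,u,f)$. Lemma \ref{lem:inv}(1) gives $f^N\in\sum_{i+j=N}(V^iW^jU^N)^G$. By \eqref{eq:adm}, $Nv(f)\ge N\min(\rho(V),\rho(W))+Nu$, as required.

(iv) \emph{$\rho(\F a)=v(a)$ for $a\in A^G$.}
The inequality $\le$ is \eqref{eq:adm}. For the other inequality we may assume that $\F a$ has a witness $(U,u,f)$. Then $f=ag$ with $g\in U$, and $g$ is invariant because $A$ is a domain. Hence $\rho(\F a)+u=v(a)+v(g)\ge v(a)+u$.

\smallskip
\emph{Step 4: the family.}
Define $w:A\to\Gamma$ by $w(f)=\rho(\gen f)$. It extends $v$ by (iv). It satisfies the ultrametric inequality by (i) and (iii). If $f$ or $g$ lies in $\z$, then $w(fg)=\infty=w(f)+w(g)$. Otherwise, Lemma \ref{lem:inv}(2) and (ii) give
\[
(N+1)w(f)+w(g)=Nw(f)+w(fg),
\]
and we may cancel $Nw(f)$.

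By (i), $w\ge\varepsilon$ on $\n$. If $f\notin\n$, then some $\gen fW_0^e$ contains an invariant $a\notin\p$, and \eqref{eq:adm} gives $0=v(a)\ge w(f)\ge0$. So $w$ is a $\Delta$-family centred at $\n$.
\end{proof}

The rings we construct are not affine, so we use the proposition in the following form.

\begin{dfn}
Let $v$ be a $\Delta$-family on an affine algebra $B$. A local domain $(R,\m)$ containing $B$ is \emph{$v$-compatible} if, for every affine $C$ with $B\subseteq C\subseteq R$, the family $v$ extends to a $\Delta$-family on $C$ centred at $\m\cap C$.
\end{dfn}

The extensions for different $C$ need not agree. The property passes to unions of chains of local inclusions.

\begin{cor}\label{cor:compatible}
Let $A$ be a $G$-domain such that $(A^G,\m)$ is local and $v$-compatible. Put $\n=N_A(\m)$. Then $A_\n$ is $v$-compatible.
\end{cor}

\begin{proof}
Every affine subalgebra of $A_\n$ lies in $C_{\n\cap C}$ for some affine $C$ with $B\subseteq C\subseteq A$. So it suffices to extend $v$ to a family on such a $C$ centred at $\n\cap C$.

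The $G$-stable affine algebras $D$ with $C\subseteq D\subseteq A$ form a directed set with union $A$. The primes
\[
N_D(\m\cap D)\cap C=\{f\in C:(\gen fD)^G\subseteq\m\}
\]
decrease as $D$ grows, and their intersection is $\n\cap C$. Since $C$ has finite Krull dimension, one of them equals $\n\cap C$. Fix the corresponding $D$.

By (G1), $D^G$ is an affine subalgebra of $A^G$ containing $B$. So $v$ extends to a family on $D^G$ centred at $\m\cap D$. Extend it to $D$ by Proposition \ref{prop:extend}, and restrict to $C$.
\end{proof}

\section{Making all syzygies free}\label{sec:embed}

The \emph{essential valuations} of a Krull domain are the normalized discrete valuations attached to its primes of height one. Suppose that a domain is the intersection of a family, of finite character, of discrete valuation rings of its fraction field. Then it is a Krull domain, and the family contains all its essential valuations \cite[Theorem 12.3]{Ma}.

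Call an inclusion $R\subseteq R'$ of Krull domains \emph{tame} if the following two conditions hold.
\begin{itemize}
\item Each essential valuation of $R'$ restricts on $\Frac R$ either to the trivial valuation or to an essential valuation of $R$.
\item Each essential valuation of $R$ is the restriction of at most one essential valuation of $R'$.
\end{itemize}
Localizations are tame, and so are composites of tame inclusions.

\begin{lem}\label{lem:tame}
\leavevmode
\begin{enumerate}
\item If $R\subseteq R'$ is tame, then every exact sequence $0\to R^r\to R^a\to R^b$ remains exact over $R'$.
\item Let $(R_i)$ be a chain of Krull domains in which all inclusions are tame. Then its union is a Krull domain, tame over each $R_i$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\q$ be a prime of $R'$ of height at most one. Then $R'_\q$ is torsion-free over $R_{\q\cap R}$, which is a field or a discrete valuation ring. So $R'_\q$ is flat over $R$, and the sequence is exact over $R'_\q$. An element of the kernel of $R'^a\to R'^b$ thus has a unique preimage in $(\Frac R')^r$, and this preimage has entries in $\bigcap_\q R'_\q=R'$.

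(2) Let $\mathcal V$ be the set of valuations of $\bigcup\Frac R_i$ that restrict to an essential valuation of $R_i$ for all large $i$. They take values in $\Z$. The restriction of $w\in\mathcal V$ to any $\Frac R_i$ is trivial or essential, and a nontrivial restriction determines $w$. Hence $\mathcal V$ has finite character.

Let $f\in\Frac R_i$ satisfy $w(f)\ge0$ for all $w\in\mathcal V$. Only finitely many essential valuations of $R_i$ are negative on $f$. None of them extends to an essential valuation of every later $R_j$, since by uniqueness these extensions would glue to an element of $\mathcal V$. So for large $j$ no essential valuation of $R_j$ is negative on $f$, and $f\in R_j$. Thus $\mathcal V$ defines $\bigcup R_i$, and both assertions follow.
\end{proof}

The next lemma is our replacement for the extension $D\subseteq D[Z,d/Z]$ of \cite{BGR}.

\begin{lem}\label{lem:frame}
Let $R$ be a Krull domain containing $\F$, and let $\varphi:R^a\to R^b$ have kernel $M$ of rank $r\ge1$. Put $G=\GL_r$. There is a $G$-domain $A$ with $A^G=R$ such that $A$ is a Krull domain, $R\subseteq A$ is tame, and the kernel of $\varphi:A^a\to A^b$ is free of rank $r$. If $R$ is countable, so is $A$.
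\end{lem}

\begin{proof}
Let $Q=\Frac R$. Choose an $a\times r$ matrix $\psi$ over $R$ whose columns are a basis of $M\otimes Q$. For each prime $\p$ of height one, choose $g_\p\in\GL_r(Q)$ such that the columns of $\psi g_\p$ are a basis of $M_\p$. We may take $g_\p=1$ whenever some $r\times r$ minor of $\psi$ lies outside $\p$. This covers all but finitely many $\p$.

Let $T$ be an $r\times r$ matrix of indeterminates, and put $T_\p=g_\p^{-1}T$. Define
\[
E=Q[T,1/\det T],\qquad E(\p)=R_\p[T_\p,1/\det T_\p],\qquad A=E\cap\bigcap_\p E(\p).
\]
Let $w_\p$ be the Gauss extension of the $\p$-adic valuation to $Q(T)$ with respect to the entries of $T_\p$. Then $E(\p)=\{f\in E:w_\p(f)\ge0\}$. The $w_\p$ have finite character, since almost all $g_\p$ are $1$. In particular, every element of $E$ is multiplied into $A$ by a nonzero element of $R$, so $\Frac A=Q(T)$.

The ring $A$ is defined by the $w_\p$ together with the essential valuations of $E$, and the latter are trivial on $Q$. Hence $A$ is a Krull domain, tame over $R$.

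Let $G$ act on $E$ by right translation of $T$. Each $E(\p)$ is stable, hence so is $A$. We have $A^G=A\cap Q=R$.

Finally, the matrix $\psi T=(\psi g_\p)T_\p$ has entries in $A$. The rings $E$ and $E(\p)$ are flat over $R$, so over each of them the columns of $\psi T$ are a basis of $\ker\varphi$. Taking the intersection, they are a basis of $\ker\varphi$ over $A$.
\end{proof}

\begin{thm}\label{thm:embed}
Let $R$ be a local Krull domain containing $\F$. There is a local inclusion of $R$ into a local unique factorization domain $S$, countable if $R$ is, such that:
\begin{enumerate}
\item the kernel of every matrix over $S$ is free of finite rank;
\item if $R$ is $v$-compatible for a family $v$, then so is $S$;
\item if $\F=\Q$, then $IS\cap R=I$ for every ideal $I$ of $R$.
\end{enumerate}
\end{thm}

\begin{proof}
Call an inclusion of local Krull domains \emph{good} if it is local, tame, and has properties (2) and (3). Composites of good inclusions are good. By Lemma \ref{lem:tame}(2), the union of a chain of good inclusions is good over each term.

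Let $\varphi$ be a matrix with nonzero kernel over a local Krull domain $(R,\m)$. Take $A$ as in Lemma \ref{lem:frame}, and put $\n=N_A(\m)$. The kernel of $\varphi$ over $A_\n$ is free.

We claim that $R\subseteq A_\n$ is good. It is tame, it is local by Lemma \ref{lem:N}, and it satisfies (2) by Corollary \ref{cor:compatible}. For (3), let $f\in IA_\n\cap R$. The ideal $(IA:_Af)$ is $G$-stable and not contained in $\n$. By Lemma \ref{lem:N} it contains an invariant outside $\m$, which is a unit. So $f\in IA\cap R=I$ by (G3).

Now well-order the matrices over $R$ and apply this step to each in turn, taking unions at limit ordinals. This gives a good extension $R^{(1)}$. By Lemma \ref{lem:tame}(1), every matrix with entries in $R$ has free kernel over $R^{(1)}$. Repeat the process to obtain $R^{(1)}\subseteq R^{(2)}\subseteq\cdots$, and let $S$ be the union. Then $R\subseteq S$ is good, and (1) holds by Lemma \ref{lem:tame}(1). The construction preserves countability.

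For nonzero $f,g\in S$, the ideal $fS\cap gS$ is isomorphic to the kernel of the matrix $(f,-g)$, so it is principal. A Krull domain with this property is factorial.
\end{proof}

\section{Detecting negative $K$-classes}\label{sec:detect}

We write $K$ for nonconnective $K$-theory; it commutes with filtered colimits of rings. For an algebra $A$, let $\cM(A)$ be the set of multiplicative seminorms $A\to[0,\infty)$ that restrict to the trivial absolute value on $\F$, with the topology of pointwise convergence. For a space $Y$, we regard the sheaf cohomology complex $R\Gamma(Y,\Z)$ as a spectrum with $\pi_{-n}=H^n(Y,\Z)$.

\begin{lem}\label{lem:lambda}
There is a map of spectra $\lambda:K(A)\to R\Gamma(\cM(A),\Z)$, natural in the algebra $A$, which induces the rank map on $\pi_0$.
\end{lem}

\begin{proof}
Work first with separated schemes $X$ of finite type over $\F$. Let $X^\an$ be the Berkovich analytification for the trivial absolute value, so that $(\Spec A)^\an=\cM(A)$. These spaces are locally compact and Hausdorff. Analytification takes open immersions, closed immersions and proper morphisms to open embeddings, closed embeddings and proper maps \cite[\S\S3.4--3.5]{Be}.

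Put $\Phi(X)=R\Gamma(X^\an,\Z)$. This presheaf has the Mayer--Vietoris property for Zariski squares. It also has it for abstract blow-up squares, by topological proper base change. These two kinds of squares generate the rh topology, and they form a complete, regular and bounded cd-structure \cite[\S2]{Vo}. By \cite[Theorem 3.4]{CHSW}, $\Phi$ therefore satisfies rh descent. That is, $\Phi$ is local with respect to maps of presheaves of spectra that induce isomorphisms on rh sheaves of homotopy groups.

The connective cover $\tau_{\ge0}K\to K$ is such a map. Indeed, by \cite[Proposition 5]{KS}, a negative $K$-class on a reduced affine $X$ vanishes after pullback along some projective birational morphism. By induction on the dimension, every negative $K$-class vanishes on an rh cover.

Since $\Phi$ has no positive homotopy groups, the rank homomorphism $K_0(X)\to H^0(X^\an,\Z)$ defines a map $\tau_{\ge0}K\to\Phi$. By locality it extends to a map $K\to\Phi$. For an arbitrary algebra $A$, take the colimit over its affine subalgebras $C$ and pull back along the maps $\cM(A)\to\cM(C)$.
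\end{proof}

We next produce classes on the loop rings of Karoubi and Villamayor. For $n\ge0$ put
\[
I_n=\Big(\prod_{i=1}^nt_i(1-t_i)\Big)\F[t_1,\dots,t_n],
\]
and let $L_n=\F\oplus I_n$ be its unitalization. Thus $L_0\cong\F\times\F$, and $L_n\subseteq\F[t_1,\dots,t_n]$ for $n\ge1$.

For a point $q$ of the cube $\square^n=[-1,1]^n$, put $s_i=t_i$ if $q_i\le0$, and $s_i=1-t_i$ if $q_i\ge0$. Define a multiplicative seminorm on $\F[t_1,\dots,t_n]$ by
\begin{equation}\label{eq:norm}
\Big|\sum_ec_es^e\Big|_q=\max_{e:\,c_e\ne0}\ \prod_i(1-|q_i|)^{e_i},
\end{equation}
with the convention $0^0=1$. When $q_i=0$, the two choices of $s_i$ give the same seminorm. Hence $|\cdot|_q$ depends continuously on $q$. It kills $t_i$ when $q_i=-1$, and it kills $1-t_i$ when $q_i=1$. We obtain a continuous map
\[
\sigma_n:\Sph^n=\square^n/\partial\square^n\longrightarrow\cM(L_n),
\]
which sends the base point to the seminorm with kernel $I_n$. For $n=0$ the base point is a disjoint point, as usual.

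\begin{lem}\label{lem:alpha}
For each $n\ge0$ there is a class $\alpha_n\in K_{-n}(L_n)$ such that $\sigma_n^*\lambda(\alpha_n)$ generates $H^n(\Sph^n,*;\Z)\cong\Z$.
\end{lem}

\begin{proof}
Take $\alpha_0=[I_0]$. For $n\ge1$, let $E_n=\F\oplus(I_{n-1}\otimes t_n\F[t_n])$. Setting $t_n=1$ on the second summand gives a surjection $E_n\to L_{n-1}$ with kernel $I_n$.

Let $D$ be obtained from $\square^n$ by collapsing to a point the union of all facets other than $q_n=1$. It is the reduced cone on $\Sph^{n-1}$, and $D/\Sph^{n-1}=\Sph^n$. Formula \eqref{eq:norm} defines a map $D\to\cM(E_n)$ compatible with $\sigma_{n-1}$ and $\sigma_n$. By naturality of $\lambda$, we get a commutative diagram
\[
\begin{array}{ccccc}
K_{1-n}(L_{n-1})&\xrightarrow{\ \partial\ }&K_{-n}(E_n,I_n)&\xleftarrow{\ \cong\ }&K_{-n}(L_n,I_n)\\[2pt]
\downarrow&&\downarrow&&\downarrow\\[2pt]
H^{n-1}(\Sph^{n-1})&\xrightarrow{\ \partial\ }&H^n(D,\Sph^{n-1})&\xleftarrow{\ \cong\ }&H^n(\Sph^n,*).
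\end{array}
\]
The upper isomorphism is Bass's excision theorem for relative $K$-groups in nonpositive degrees \cite[Chapter XII, \S8]{Ba}. Since $D$ is contractible, the lower boundary map is an isomorphism on reduced cohomology. So we may take for $\alpha_n$ the image of $\partial\alpha_{n-1}$ in $K_{-n}(L_n)$.
\end{proof}

\begin{prop}\label{prop:seed}
Let $n\ge2$, and let $\Delta$ be the unit sphere of $\R^n$. There are a normal affine domain $B_n$ with an augmentation $B_n\to\F$, a $\Delta$-family $v_n$ on $B_n$, and a class $\beta_n\in K_{-n}(B_n)$, such that:
\begin{enumerate}
\item for every field $k\supseteq\F$, the family $v_n$ extends to a family on $k\otimes B_n$ centred at the augmentation ideal;
\item $\beta_n$ has infinite order in $K_{-n}(S)$ for every $v_n$-compatible local domain $S$.
\end{enumerate}
\end{prop}

\begin{proof}
We first check that $L_n$ is integrally closed. An element $f$ of its integral closure is a polynomial. The restriction of $f$ to each hyperplane $t_i=0$ or $t_i=1$ is algebraic over $\F$, hence constant. Since $n\ge2$, the union of these hyperplanes is connected, so the constants agree. Thus $f\in\F+I_n$.

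By finiteness of normalization, $L_n$ is the directed union of its normal affine subalgebras. Choose one of them, $B_n$, such that $\alpha_n$ comes from a class $\beta_n\in K_{-n}(B_n)$. It inherits the augmentation $L_n\to\F$.

Identify $\R^n$ with the interior of $\square^n$ by $q(y)_i=\operatorname{sgn}(y_i)(1-e^{-|y_i|})$. For $x\in\Delta$ and $f\in B_n$, put
\[
v_n(f)(x)=-\log|f|_{q(x)}.
\]
On the polynomial ring these are nonnegative monomial valuations, and their value on $\prod t_i(1-t_i)$ is $\sum|x_i|>0$. So $v_n$ is a $\Delta$-family centred at the augmentation ideal. The same formula works with coefficients in $k$, which proves (1).

Let $\Sigma\Delta$ be $[0,\infty]\times\Delta$ with each end collapsed to a point. Any $\Delta$-family $w$ on an algebra $C$, centred at $\p$, defines a map
\[
\Sigma w:\Sigma\Delta\to\cM(C),\qquad(\tau,x)\mapsto\big(f\mapsto e^{-\tau\,w(f)(x)}\big).
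\]
At $\tau=0$ and $\tau=\infty$ we take the $\{0,1\}$-valued seminorms with kernels $w^{-1}(\infty)$ and $\p$, respectively. This map is continuous, because each $w(f)$ is either $0$, or $\infty$, or a continuous function bounded between two positive constants.

We have $|f|_{q(\tau x)}=|f|_{q(x)}^\tau$ for $0<\tau<\infty$. So under the identification $\Sigma\Delta=\R^n\cup\{\infty\}=\Sph^n$, the map $\Sigma v_n$ is $\sigma_n$ followed by restriction to $B_n$.

Now let $S$ be $v_n$-compatible, and let $C$ be affine with $B_n\subseteq C\subseteq S$. Choose a family $w$ on $C$ extending $v_n$. By Lemma \ref{lem:alpha}, the homomorphism
\[
(\Sigma w)^*\lambda:K_{-n}(C)\to H^n(\Sph^n,\Z)
\]
sends the image of $\beta_n$ to a generator. So $\beta_n$ has infinite order in every such $K_{-n}(C)$, and hence in their colimit $K_{-n}(S)$.
\end{proof}

For $n=1$ the argument fails, as it must: $L_1$ is the ring of a nodal curve and is not normal.

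\section{Proof of Theorem \ref{thm:main}}

Let $\F$ be the prime field of $k$. For $n\ge2$, take $B_n$, $v_n$ and $\beta_n$ from Proposition \ref{prop:seed}. In positive characteristic put $B_1=\F$. In characteristic zero put
\[
B_1=\Q[x,y,z]/(z^2-x^5-y^5),
\]
augmented at the origin. This is a two-dimensional hypersurface with an isolated singularity, so it is normal.

\subsection*{The ring, and parts (a) and (b)}
Each $B_n$ is a normal affine domain over a perfect field and has a rational point. It is therefore geometrically normal and geometrically integral. Hence
\[
P_j=k\otimes B_1\otimes\dots\otimes B_j
\]
is a normal Noetherian domain. The inclusion $P_j\subseteq P_{j+1}$ is flat, and primes extend to primes, so it is tame. By Lemma \ref{lem:tame}(2), $P=\bigcup P_j$ is a Krull domain. Let $R$ be its localization at the kernel of the augmentation $P\to k$.

Fix $n\ge2$. The augmentations of the other factors give a retraction $P\to k\otimes B_n$. Pull back the family of Proposition \ref{prop:seed}(1) along it and localize. This extends $v_n$ to a family on $R$ centred at the maximal ideal. So $R$ is $v_n$-compatible for every $n\ge2$.

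Let $S\supseteq R$ be given by Theorem \ref{thm:embed}. It is factorial, and every finitely presented $S$-module has a resolution of length at most two by finite free modules. This gives (a). The ring $S$ is $v_n$-compatible for every $n\ge2$, so Proposition \ref{prop:seed}(2) gives (b).

\subsection*{Part (c)}
Assume $\F=\Q$. We use three results of Corti\~nas, Haesemeyer, Walker and Weibel \cite{CHWW}. Here $A$ is any $\Q$-algebra, and $H^*_\cdh(A,\cO)$ means the colimit of the cdh cohomology groups of its affine subalgebras.
\begin{enumerate}
\item[(C1)] $K_m(A)=K_m(A[t_1,\dots,t_d])$ if and only if $NK_j(A)=0$ for all $j$ with $m-d<j\le m$ \cite[Theorem 0.1]{CHWW}.
\item[(C2)] $NK_{-1}(A)$ has a direct summand $H^1_\cdh(A,\cO)\otimes_\Q t\Q[t]$, its part of Adams weight one \cite[Theorem 0.4]{CHWW}.
\item[(C3)] $H^0_\cdh(A,\cO)=A$ if $A$ is a normal domain \cite[Proposition 2.5]{CHWW}.
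\end{enumerate}
By (C1), (C2) and \eqref{eq:range}, it suffices to prove that $H^1_\cdh(S,\cO)\ne0$.

First we show that
\begin{equation}\label{eq:notin}
z(xy)^e\notin(x^{e+1},y^{e+1})S\qquad\text{for all }e\ge0.
\end{equation}
By Theorem \ref{thm:embed}(3), it is enough to check this in $R$. The ring $R$ maps onto the local Artinian ring $(k\otimes B_1)/(x^{e+1},y^{e+1})$. That ring is free over $k[x,y]/(x^{e+1},y^{e+1})$ with basis $1,z$, so $z(xy)^e$ is nonzero in it.

Next we construct a class on $X=\Spec B_1$. Let $o$ be the origin, and let $U=X\setminus\{o\}=D(x)\cup D(y)$. Let $Y\to X$ be the normalized blow-up of the ideal $(x,y)$, and let $Z$ be its reduced fibre over $o$. The morphism is an isomorphism over $U$. Cover $Y$ by the two charts $Y_x$ and $Y_y$ on which $x$, respectively $y$, generates $(x,y)\cO_Y$. The rational function $\zeta=z/(xy)$ satisfies
\[
\zeta^2=x\,(x/y)^2+y\,(y/x)^2.
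\]
Since $Y$ is normal, $\zeta$ is regular on $Y_x\cap Y_y$, and it vanishes on $Z\cap Y_x\cap Y_y$. It therefore defines a \v Cech class in $H^1(Y,\cO)$ that restricts to zero on $Z$. The abstract blow-up sequence
\[
H^1_\cdh(X,\cO)\to H^1_\cdh(Y,\cO)\oplus H^1_\cdh(o,\cO)\to H^1_\cdh(Z,\cO)
\]
is exact, so the image of this class in $H^1_\cdh(Y,\cO)$ lifts to some $\eta\in H^1_\cdh(X,\cO)$. The restriction of $\eta$ to $U$ is the Mayer--Vietoris boundary of $\zeta$ for the cover $\{D(x),D(y)\}$.

Suppose that $\eta$ vanishes in $H^1_\cdh(S,\cO)$. Then it vanishes over some affine $C$ with $B_1\subseteq C\subseteq S$. Since $S$ is normal, we may take $C$ normal. Let $U_C=D(x)\cup D(y)\subseteq\Spec C$. By (C3), the Mayer--Vietoris sequence of $U_C$ contains the exact sequence
\[
C[1/x]\oplus C[1/y]\longrightarrow C[1/(xy)]\longrightarrow H^1_\cdh(U_C,\cO).
\]
The element $\zeta$ maps to zero, so $z/(xy)=a/x^{e+1}+b/y^{e+1}$ for some $a,b\in C$ and $e\ge0$. Then $z(xy)^e=ay^{e+1}+bx^{e+1}$, contradicting \eqref{eq:notin}. Hence $H^1_\cdh(S,\cO)\neq0$, and the theorem is proved. \qed

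\end{document}
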